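# Edge universality and a phase transition for the planar Coulomb gas with potential-theoretic weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sinclair and Yattselev proved boundary universality for $N$ planar charges attracted to a charged conductor, at the determinantal inverse temperature $\beta=2$. We study this gas at arbitrary temperature. For every $\beta>4$ we prove that the microscopic point process at the boundary converges to a limit that does not depend on the conductor or on the boundary point. For every $\beta>0$ we determine the density inside the conductor up to constant factors, and we find a phase transition at $\beta=4$. Both results include the Coulomb gas confined to a smooth Jordan domain by a hard wall.

## 1. Results

Let $K$ be the closed region bounded by a $C^\infty$ Jordan curve $\Gamma$. Let $\omega$ be its equilibrium measure and $\omega'$ the density of $\omega$ in arclength. Let $g$ be the Green function of the complement of $K$ with pole at infinity, extended by zero on $K$. We consider the probability density on $\mathbb C^N$ proportional to
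$$\prod_{i<j}|z_i-z_j|^\beta\prod_j e^{-\beta s g(z_j)}.\tag{1}$$
Throughout, $(1+c_0)N\le s\le\infty$ for a fixed $c_0>0$. The value $s=\infty$ confines the particles to $K$. For $\beta=2$, (1) is the ensemble of [SY].

Choose any points $\zeta_N\in\Gamma$, with counterclockwise unit tangents $\tau_N$, and put
$$X_N=\{N\omega'(\zeta_N)(z_j-\zeta_N)/\tau_N:\ 1\le j\le N\}.$$
In the limit, $K$ becomes the upper half-plane.

**Theorem 1 (universality).** *Let $\beta>4$ and $N/s\to\ell\in[0,1)$. Then $X_N$ converges in law to a point process that depends only on $\beta$ and $\ell$. This process is stationary and ergodic under horizontal translations. It has one point per unit length, and its intensity at height $y\ge1$ is comparable to $y^{-\beta/2}$. It is the only process with the properties (A)–(D) of Section 5.*

Let $\rho_N$ be the one-point intensity of (1), and let $d(z)=\operatorname{dist}(z,\Gamma)$. Let $G_a$ be the Green function of the interior $K^\circ$ with pole at $a$, extended by zero. Put
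$$S(a)=\sum_jG_a(z_j),\qquad u_N(a)=\mathbb E S(a).$$

**Theorem 2 (phase transition).** *Uniformly for large $N$ and for $a\in K$ with $L:=Nd(a)\ge2$,*
$$\begin{array}{lll}
\beta<4:&\rho_N(a)\asymp d(a)^{-2},&u_N(a)=(\frac2\beta-\frac12)\log L+O(1),\\[2pt]
\beta=4:&\rho_N(a)\asymp d(a)^{-2}/\log L,\quad&u_N(a)=\frac14\log\log L+O(1),\\[2pt]
\beta>4:&\rho_N(a)\asymp d(a)^{-2}L^{2-\beta/2},&u_N(a)=O(1).
\end{array}$$
*In particular, the expected number of particles in a fixed closed disc in $K^\circ$ has order $1$, $1/\log N$ and $N^{2-\beta/2}$ in the three cases.*

### Previous work

At $\beta=2$, boundary universality for (1) is due to Lubinsky [L] for $s=\infty$, and to Sinclair and Yattselev [SY] in general. For random normal matrices, Hedenmalm and Wennman [HW] proved soft-edge universality, and Cronvall and Wennman [CW] proved hard-edge universality. Johansson and Viklund [JV] found the free energy of (1) with a hard wall. All these results require $\beta=2$.

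For the one-dimensional log-gas, uniqueness of the infinite-volume state is known at every $\beta$ [EHL, A, CL]. Those proofs use convexity in ordered coordinates, which fails in the plane. In the planar bulk, Boursier and Leblé [BL] recently obtained a limiting process for $0<\beta\le2$. To my knowledge, Theorem 1 is the first universality theorem for the edge point process of a two-dimensional Coulomb gas at a fixed $\beta\ne2$. Even the existence of the limit for the disc appears to be new.

For counter-ions near a charged line, Šamaj and Trizac [ST] extrapolated from finite systems and predicted that the decay of the density changes at strong coupling. They proposed the exponent $2$ at $\beta=4$ and about $1.5$ at $\beta=6$. For (1), Theorem 2 locates the change exactly and gives different laws: a logarithmic correction at $\beta=4$, and the exponent $3$ at $\beta=6$.

I do not prove uniqueness of the edge limit for $\beta\le4$, $\beta\neq2$, although tightness holds for all $\beta$. The endpoint $\ell=1$ is not treated.

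### Method

Section 2 adapts Thoma's isotropic averaging [T] and the Lagrange polynomial identity used by Ameur and Romero [AR]. Section 3 uses a Ward identity, in the tradition of [J, LS]. The Gibbs formalism of Section 5 follows [DHLM], and stationarity is proved by the method of Fröhlich and Pfister [FP], as in [CL].

The main new step is Section 6. We exchange a long piece of two independent configurations, after deforming it by the harmonic extension of the difference of their counting functions. For a piece of length $L$, this costs energy $o(\log L)$, while the choice of the cut gains entropy of order $\log L$. This is an entropy–energy argument in the sense of Simon and Sokal [SS]. The use of two copies is inspired by Sheffield's cluster swapping [Sh].

## 2. Bounds on the density and the potential

Rescale so that $K$ has capacity one. In Sections 2–4, $\beta>0$ is arbitrary, $N$ is large, and constants depend only on $K,\beta,c_0$. Write
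$$U^\sigma(z)=\int\log|z-w|\,d\sigma(w),\quad \nu=\sum_j\delta_{z_j}-N\omega,\quad\delta(z)=d(z)+\frac1N,\quad\kappa=2-\frac\beta2 .$$
Then $g=U^\omega$.

Let $a\in K$ with $d(a)\ge1/N$, and put $r(z)=|z-a|+d(a)$. Let $\omega_a$ be harmonic measure from $a$, and set
$$H_a=U^{\omega_a}=G_a+\log|\cdot-a|.$$
The Riemann maps of both sides of $\Gamma$ are smooth up to the boundary. The explicit formulas for the disc therefore give the following facts.

* $H_a(a)=\log d(a)+O(1)$, and $|\nabla^kH_a|\lesssim r^{-k}$ off $\Gamma$ for $k=1,2$.
* The $k$-th derivative of the density of $\omega_a$ is $O(d(a)r^{-2-k})$.
* On $K$ we have $\sinh G_a(z)\asymp\min(x,\sqrt x)$, where $x=d(a)d(z)/|z-a|^2$. Hence
$$\int_{\{y\le d\le 2y\}}\sinh G_a\,dA\lesssim y\min(y,d(a)).\tag{2}$$

We also need tilted gases, whose density is (1) multiplied by $\prod_je^{\beta q(z_j)}$, where
$$q=tH_a-\iota G_a=(t-\iota)H_a+\iota\log|\cdot-a|,\qquad t\in[0,1],\quad\iota\in\{0,1\}.$$
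Lemmas 3–5 hold uniformly in these tilts.

**Lemma 3.** *The intensity satisfies $\rho\lesssim\delta^{-2}$ on $K$ and $\rho\lesssim N^2e^{-\beta(s-N)g}$ off $K$. If $q=0$, then $\rho(z)\gtrsim N^2$ at some $z\in K$ with $2/N\le d(z)\le4/N$.*

*Proof.* Put $f(z)=\sum_{j\ge2}\log|z-z_j|+q(z)-Ng(z)$. There is a measure $m$ on the variables $z_2,\dots,z_N$ such that, for all $\psi\ge0$,
$$\mathbb E\sum_j\psi(z_j;\text{other points})=\iint\psi(z;\cdot)\,e^{\beta f(z)-\beta(s-N)g(z)}\,dm\,dA(z).\tag{3}$$
Let $\tilde\rho=\int e^{\beta f}dm$, and let $M=\max_K\delta^2\tilde\rho$ be attained at $z_0$. Outside $K$, the function $e^{\beta f}$ is bounded and subharmonic, so $\tilde\rho\le MN^2$ there. It suffices to bound $M$.

Put $\delta_0=\delta(z_0)$. On $B(z_0,\delta_0/2)$ we have $\tilde\rho\lesssim\tilde\rho(z_0)$. On this disc, $f$ is a subharmonic function plus a function of bounded oscillation. Indeed, $(t-\iota)H_a-Ng$ is harmonic in $K^\circ$ and $O(N)$-Lipschitz everywhere, and the disc meets $\Gamma$ only if $\delta_0\le2/N$.

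Let $n$ be the number of particles in $B=B(z_0,\delta_0/10)$. For $z\in B$, Jensen's formula gives
$$f(z)+(\log2)\,\#\{j\ge2:z_j\in B\}\le C+\operatorname{avg}_{\partial B(z,2\delta_0/5)}f .$$
Exponentiating and using (3), we get $\mathbb E[n2^{\beta n}]\lesssim M$.

Also $f(z_0)\le C+\operatorname{avg}_Bf$, so Hölder's inequality gives
$$\log\tilde\rho(z_0)\le C+\operatorname{avg}_B\log\tilde\rho .\tag{4}$$
Since $\tilde\rho\lesssim\tilde\rho(z_0)$ on $B$, the average of $\tilde\rho$ over any subset of $B$ of area comparable to $|B|$ is $\gtrsim\tilde\rho(z_0)$. Taking the subset $B\cap K$ gives $\mathbb En\gtrsim M$. By convexity,
$$(\mathbb En)2^{\beta\mathbb En}\lesssim M\lesssim\mathbb En .$$
Hence $M\lesssim1$.

Now let $q=0$. Then $\tilde\rho$ attains its global maximum on $\Gamma$. The expected number of particles in $K\cap\{d>A/N\}$ is $O(N/A)$. Taking $A$ large and counting the remaining mass shows that $\max_\Gamma\tilde\rho\gtrsim N^2$. Apply (4) and its consequence to the disc of radius $4/N$ about a maximizer. ∎

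Let $\lambda(z)$ be the average of $\log|\cdot|$ over $B(z,1/N)$, and let
$$h=\sum_j\lambda(\cdot-z_j)-Ng .$$

**Lemma 4.** *For each $o\in\Gamma$ there is a random variable $\Lambda_o\ge1$, with $\mathbb E\Lambda_o^p\le C_p$ for every $p$, such that*
$$|h(z)-h(o)|\le\Lambda_o\log(2+N|z-o|)\qquad(z\in\mathbb C).$$

*Proof.* Write $[z]=2+N|z-o|$. Let $f_j$ be the function $f$ formed from all particles except $z_j$, and put
$$Y=\sum_j[z_j]^{-3}\int[\zeta]^{-3}e^{\beta(f_j(\zeta)-f_j(z_j))}N^2dA(\zeta)+\frac1N\sum_j|z_j-o|.$$
By (3), the bound $\tilde\rho\lesssim N^2$ and Lemma 3, we have $\mathbb EY\lesssim1$. So $\Lambda=\log(e+Y)$ has bounded moments.

Apply Jensen's inequality on $B(\zeta,1/N)$ to the $j$-th integral. We have $\log|\cdot|\le\lambda$, and the increments of $\lambda$ and $H_a$ over a distance $x$ are $O(\log(2+Nx))$. This gives
$$h(\zeta)\le h(z_j)+C\Lambda\log([\zeta][z_j])\qquad\text{for all }\zeta,j.\tag{5}$$

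Put $A=\Lambda\log[z_j]$. By (5) and Jensen's formula, $O(A)$ particles lie within $4/N$ of $z_j$. Their contribution to $h$ is $O(NA)$-Lipschitz. The contribution of the other particles is harmonic on $B(z_j,3/N)$. Harnack's inequality and (5) now give $h\ge h(z_j)-CA$ on $\bar B(z_j,1/N)$.

Let $z_*$ be the particle nearest to $o$. By (5) with $\zeta=z_*$, on the union of these small discs we have
$$h(z)\ge h(z_*)-C\Lambda\log([z][z_*]).$$
Off the discs, $h$ is bounded and superharmonic, and $[z]\lesssim[z_*]N|z-z_*|$. Apply the minimum principle there to $h+C\Lambda\log(N|z-z_*|)$. Together with (5), this gives
$$|h(z)-h(z_*)|\lesssim\Lambda\log([z][z_*])\qquad(z\in\mathbb C).$$

It remains to bound $[z_*]$. Let $R=\min(|z_*-o|/2,1)$. Since $|z_*-o|\le Y$, we have $\log[z_*]\lesssim\Lambda+\log(2+NR)$. If $NR>1$, then $h+Ng$ is harmonic on $B(o,R)$, and the mean of $g$ on $\partial B(o,R)$ is $\gtrsim R$. Thus $NR\lesssim\Lambda\log[z_*]$. It follows that $\log[z_*]\lesssim\Lambda$, and we take $\Lambda_o=C\Lambda^2$. ∎

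We record two consequences. By Jensen's formula, $B(z,\delta(z)/5+1/N)$ contains $O(\Lambda_o\log(2+N\delta(z)))$ particles, where $o\in\Gamma$ is nearest to $z$.

Next, suppose that $\psi$ is smooth and bounded and that $\Delta\psi$ is supported in $B(o,R)$. Then
$$\Big|\int\psi\,d\nu\Big|\lesssim\Lambda_o\log(2+NR)\int\sup_{B(z,2/N)}|\Delta\psi|\,dA(z).\tag{6}$$
For charges smeared over discs of radius $1/N$, this is Green's formula. Smearing changes $\psi(z_j)$ by $O(N^{-2}\sup_{B(z_j,1/N)}|\Delta\psi|)$. By Jensen's formula, each relevant disc of radius $1/N$ contains $O(\Lambda_o\log(2+NR))$ particles, which gives (6).

## 3. A Ward estimate

Put $p=1+d(a)/r^2$. Then $\int_\Gamma p\,|dz|\lesssim1$, and $p\lesssim1/r$ near $K$.

**Lemma 5.** *Let $\sigma$ be a signed measure of mass zero on $\Gamma$, with a smooth density whose $k$-th derivative is $O(p\,r^{-k})$ for $k=0,1,2$. Then, for the gas tilted by $q$,*
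$$\mathbb E\sum_jU^\sigma(z_j)=-t\,U^\sigma(a)+O(1).$$
*If $q=0$ and also $|\nabla U^\sigma|\lesssim p$, then $\mathbb E|\sum_jU^\sigma(z_j)|\lesssim1$.*

*Proof.* Let $\gamma(x)$ parametrize $\Gamma$ by arclength. Let $\Sigma$ be a bounded primitive of $\sigma$, and put $V=\gamma'\Sigma/\omega'$. Define a vector field by
$$v\big(\gamma(x)+iy\gamma'(x)\big)=\chi\Big(\frac y{|\gamma(x)-a|}\Big)\big(V(x)+iyV'(x)\big),$$
where $\chi$ is a smooth cutoff with small support, equal to $1$ near $0$. The field $v$ is tangent to $\Gamma$, and $|z-a|\asymp r$ on its support. Differentiation gives
$$|v|\lesssim1,\quad|\nabla v|\lesssim p+\frac{|y|}{r^2},\quad|\nabla^2v|\lesssim\frac1{r^2},\quad|\bar\partial v|+|v\cdot\nabla G_a|\lesssim\frac{|y|}{r^2},\quad|v\cdot\nabla g|\lesssim|y|p .$$

Let $k(z,w)=(v(z)-v(w))/(z-w)$, with $k(z,z)=\partial v(z)$. Integration by parts along $\Gamma$ gives
$$\operatorname{Re}\int k(z,w)\,d\omega(w)=v\cdot\nabla g(z)-U^\sigma(z).$$
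This function has $\omega$-integral zero. Integration by parts in the particle positions therefore gives $\mathbb E[FA+\sum_jv(z_j)\cdot\nabla_jF]=0$ for bounded Lipschitz $F$, where
$$A=\sum_j\Big[-\beta NU^\sigma+\kappa\operatorname{Re}\partial v-\beta(s-N)v\cdot\nabla g+\beta v\cdot\nabla q\Big](z_j)+\frac\beta2\operatorname{Re}\iint k\,d\nu\,d\nu .$$
For $s=\infty$ the third term is absent, and tangency of $v$ removes the boundary term.

We estimate the terms in $L^1$, using
$$\sum_{\text{dyadic }r\ge1/N}r^{-1}\log^3(2+Nr)\lesssim N.\tag{7}$$
By Lemma 3 and (7), the terms containing $\partial v$ and $v\cdot\nabla g$ are $O(N)$. The same is true of $\sum_jv\cdot\nabla G_a(z_j)$.

The rest of $v\cdot\nabla q$ is $t\psi$, where $\psi=\operatorname{Re}(v/(z-a))$. We have $\int\psi\,d\omega=-U^\sigma(a)$, and $|\nabla^m\psi|\lesssim r^{-1-m}$ for $m\le2$. A dyadic decomposition, (6) and (7) give $\mathbb E|\int\psi\,d\nu|\lesssim N$.

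For the double integral, take a partition of unity $\chi_Q$ subordinate to discs $Q$ of bounded overlap and radius $\delta_Q/10$. Here $\delta_Q$ and $r_Q$ denote the values of $\delta$ and $r$ at the centre of $Q$. Put $\psi_Q=\chi_Q\bar\partial v$. By Cauchy's formula, $k=\sum_Qk_Q$, where
$$k_Q(z,w)=-\frac1\pi\int\frac{\psi_Q(\xi)\,dA(\xi)}{(z-\xi)(w-\xi)},\tag{8}$$
with a principal value on the diagonal. This is the difference quotient of the Cauchy transform of $\psi_Q$. Since $|\psi_Q|+\delta_Q|\nabla\psi_Q|\lesssim\delta_Q/r_Q^2$, we get $|k_Q|\lesssim\delta_Q/r_Q^2$.

Let $\nu_Q$ be the restriction of $\nu$ to the concentric disc of radius $\delta_Q/5+1/N$. Its total variation is $O(M_Q)$, where $M_Q=\Lambda_o\log(2+N\delta_Q)$ and $o$ is a nearest boundary point.

On $2Q$, the potential of $\nu-\nu_Q$ is harmonic. It equals $h$ minus the potential of $\nu_Q$ with its point charges smeared, so its mean oscillation on $2Q$ is $O(M_Q)$. Its gradient on $Q$ is therefore $O(M_Q/\delta_Q)$.

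Use the bound on $k_Q$ for $\nu_Q\otimes\nu_Q$, and use (8) for the other terms. This gives $|\iint k_Q\,d\nu\,d\nu|\lesssim M_Q^2\delta_Q/r_Q^2$. There are $O(r/\delta)$ discs with $r_Q\asymp r$ and $\delta_Q\asymp\delta$. Hence (7) gives $\mathbb E|\iint k\,d\nu\,d\nu|\lesssim N$.

We have shown that, for $|F|\le1$,
$$\mathbb E\Big[F\sum_jU^\sigma(z_j)\Big]=-tU^\sigma(a)\,\mathbb EF+\frac1{\beta N}\mathbb E\sum_jv(z_j)\cdot\nabla_jF+O(1).$$
For the first claim take $F=1$. For the second take $F=\tanh\sum_jU^\sigma(z_j)$, and bound the gradient term by Lemma 3. ∎

## 4. Proof of Theorem 2

In this section $s$ stays fixed when the number of particles changes. Put $S_j=\sum_{i\ne j}G_{z_j}(z_i)$.

**Proposition 6.** *Let $a\in K$ with $L=Nd(a)\ge1$, and let $\psi\ge0$ be supported in $K\cap\{d\ge1/N\}$. Then*
$$\rho_{N+1}(a)\asymp L^\kappa d(a)^{-2}\,\mathbb E_Ne^{-\beta S(a)},\tag{9}$$
$$\mathbb E_{N+1}\sum_j\psi(z_j)e^{\beta S_j}\lesssim\int\psi\,(Nd)^\kappa d^{-2}\,dA.\tag{10}$$

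*Proof.* Apply Lemma 5 to $\sigma=\omega_a-\omega$. Lemma 3 gives $\mathbb E\sum_jg(z_j)\lesssim1$. So the tilted mean of $\sum_jH_a(z_j)$ is $-t\log d(a)+O(1)$. Integrating in $t$,
$$\mathbb E_N\exp\Big(\beta\sum_j(H_a-\iota G_a)(z_j)\Big)\asymp d(a)^{-\beta/2}\,\mathbb E_Ne^{-\iota\beta S(a)}.$$
Multiply the left side by $c_N=(N+1)Z_N/Z_{N+1}$, where $Z_N$ normalizes (1). For $\iota=1$ the product is $\rho_{N+1}(a)$. For $\iota=0$ it is the intensity of the particles weighted by $e^{\beta S_j}$.

It remains to show that $c_N\asymp N^\kappa$. The last claim of Lemma 3 gives $c_N\gtrsim N^\kappa$. If $d(a)=1/N$, then $u_N(a)\lesssim1$ by (2) and Lemma 3. Jensen's inequality and the bound $\rho_{N+1}\lesssim N^2$ then give $c_N\lesssim N^\kappa$. ∎

By Jensen's inequality, (9) implies
$$\rho_{N+1}(a)\gtrsim L^\kappa d(a)^{-2}e^{-\beta u_N(a)}.\tag{11}$$

**Lemma 7.** *For every finite set $Z\subset K^\circ\setminus\{a\}$,*
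$$\sinh\sum_{z\in Z}G_a(z)\le\sum_{z\in Z}\sinh G_a(z)\,\exp\sum_{w\in Z\setminus\{z\}}G_z(w).$$

*Proof.* By conformal invariance we may take the unit disc and $a=0$. Let $B$ be the Blaschke product with zero set $Z$. Since $1/B=\bar B$ on the circle, the residue theorem for $1/(zB)$ gives
$$\overline{B(0)}-\frac1{B(0)}=\sum_{z\in Z}\frac1{zB'(z)}.$$
Take absolute values. ∎

By (2) and Lemma 3, the particles with $d(z_j)\le2/N$ or $d(z_j)\ge d(a)$ contribute $O(1)$ to $u_N(a)$. Call the other particles in $K$ *intermediate*.

**Case $\beta>4$.** Formula (9) gives the upper bound on $\rho_N$. Since $\kappa<0$, summing (2) over dyadic layers gives $u_N\lesssim1$. Then (11) gives the lower bound on $\rho_N$.

**Case $\beta<4$.** Lemma 3 and (11) give $\beta u_N(a)\ge\kappa\log L-C$.

Call an intermediate particle *bad* if $e^{\beta S_j}>L^\kappa(d(z_j)/d(a))^{\kappa/2}$. By (10), bad particles have intensity $O(d^{-2}(d/d(a))^{\kappa/2})$. By (2), they contribute $O(1)$ to $u_N(a)$.

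Let $S'$ be the contribution to $S(a)$ of the remaining intermediate particles. Lemma 7, Lemma 3 and (2) give $\mathbb E\sinh S'\lesssim L^{\kappa/\beta}$. Hence $\beta u_N(a)\le\kappa\log L+C$. Now (11) gives the lower bound on $\rho_N$, and Lemma 3 gives the upper bound.

**Case $\beta=4$.** Let
$$R_N=1+\sup_{a\in K,\ L\ge2}\rho_N(a)\,d(a)^2\log L .$$
Lemma 3 gives $R_N\lesssim\log N$. By Hölder's inequality and (10), the intensity weighted by $e^{S_j}$ is $O(d^{-2}(R_N/\log(Nd))^{3/4})$.

Let $S'$ now be the contribution of all intermediate particles. Lemma 7 and (2) give $\mathbb E\sinh S'\lesssim R_N^{3/4}(\log L)^{1/4}$. Together with (11), this yields
$$-\log R_{N+1}-C\le4u_N(a)-\log\log L\le3\log R_N+C.\tag{12}$$

Transfer everything to the unit disc by a fixed Riemann map, which is bi-Lipschitz. Let $d_0\asymp d(a)$ be the distance from $a$ to the unit circle, and assume that $L$ is large. Let $B'$ be the concentric disc of radius $1-d_0/\sqrt L$, with Green function $G'$.

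The integral $\int_{B'}G'_a\rho_{N+1}$ equals $u_{N+1}(a)$ minus an average of $u_{N+1}$ over $\partial B'$. By (12), it is at most $C(1+\log R_{N+1}+\log R_{N+2})$.

On the other hand, $\phi=\mathbb E_Ne^{-4S}$ is subharmonic, since $e^{-S}$ is the modulus of a Blaschke product. For $2d_0/\sqrt L\le y\le d_0/2$, on the circle of radius $1-y$, the function $G'_a$ is at least $cy$ times the Poisson kernel of that circle at $a$. So (9) gives
$$\int_{B'}G_a'\rho_{N+1}\gtrsim\phi(a)\int_{2d_0/\sqrt L}^{d_0/2}\frac{dy}y\gtrsim\rho_{N+1}(a)\,d(a)^2\log L .$$
Bounded values of $L$ are covered by Lemma 3. Thus $R_{N+1}\lesssim1+\log R_{N+1}+\log R_{N+2}$, and so $R_{N+1}\le C+R_{N+2}/2$.

This holds uniformly while the number of particles increases by $c_0N/2$. Iterating, and using $R_n\lesssim\log n$ at the last step, gives $R_N\lesssim1$. Now (12) and (11) complete the proof. ∎

## 5. Limit points

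From now on $\beta>4$. Write points as $z_j=x_j+iy_j$, and put $\langle x\rangle=1+|x|$. Let
$$D(x)=\#\{j:0<x_j\le x\}-x,$$
where for $x<0$ the count means $-\#\{j:x<x_j\le0\}$. Let $\chi(x+iy)=\chi_0(x)\chi_0(y)$, where $\chi_0$ is an even smooth cutoff equal to $1$ near $0$. Put
$$V_\ell(y)=\pi y+2\pi\max(-y,0)/\ell ,$$
with $V_0(y)=\pi y$ for $y\ge0$ and $V_0(y)=+\infty$ for $y<0$.

Consider the following properties of a point process $X$.

**(A)** Its intensity is $O(\langle y\rangle^{-\beta/2})$.

**(B)** For all $p<\infty$, and all smooth $\psi$ supported in a disc of radius $R$ with real centre,
$$\Big\|\sum_j\psi(z_j)-\int_{\mathbb R}\psi\Big\|_{L^p}\le C_p\log(2+R)\int\sup_{B(z,1)}|\Delta\psi|\,dA(z).$$

**(C)** For $f\in C_c^\infty(-4,4)$ and $r\ge1$, we have $\mathbb E|\int f(x/r)\,dD(x)|\le C\|f\|_{C^5}$.

**(D)** Let $Q$ be a square centred at $0$. Given $X\setminus Q$ and the number of points in $Q$, those points have density proportional to
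$$\prod_{i<j}|z_i-z_j|^\beta\prod_ie^{\beta U(z_i)-\beta V_\ell(y_i)},\qquad U(z)=\lim_{k\to\infty}\sum_{w\in X\setminus Q}\chi(2^{-k}w)\log|1-z/w| .$$

**Proposition 8.** *The sequence $X_N$ is tight, and every limit point satisfies (A)–(D).*

*Proof.* Lemma 3 and Theorem 2 give tightness and (A). Estimate (6) gives (B).

For (C), let $\|f\|_{C^5}\le1$. Place $f(\cdot/r)$ on $\Gamma$ using rescaled arclength from $\zeta_N$, and let $F$ be its bounded harmonic extension to both sides of $\Gamma$. Then $F-\int F\,d\omega=U^\sigma$, where $2\pi\sigma$ is the jump of the normal derivative of $F$.

Take $a$ at distance $r/N$ from $\zeta_N$ along the inward normal. Poisson's formula gives
$$|\nabla^kF(z)|\lesssim d(a)\,(|z-a|+d(a))^{-k-1},\qquad k=1,2,3 .$$
So Lemma 5 gives $\mathbb E|\int F\,d\nu|\lesssim1$.

By the gradient bound, Theorem 2 and Lemma 3, projecting the particles onto $\Gamma$ changes $\int F\,d\nu$ in $L^1$ by at most $C\int|y|\langle y\rangle^{-\beta/2}dy+o(1)$. This is bounded because $\beta>4$. The same density bounds show that large heights are uniformly negligible in a bounded strip. Fatou's lemma now gives (C).

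For (D), work in rescaled coordinates with $z\in Q$. Split the potential $\sum_{w\in X_N\setminus Q}\log|1-z/w|$ using $\chi(w/R)$. The far part is a sum of values of
$$\psi(w)=(1-\chi(w/R))\log|1-z/w| .$$
Here $\Delta\psi=O(R^{-3})$, and $\Delta\psi$ is supported where $|w|\asymp R$. By (6), the far part equals $N\int\psi\,d\omega+O(\Lambda_{\zeta_N}R^{-1}\log R)$, uniformly in $z\in Q$.

As $N\to\infty$, we have $Ng\to2\pi\max(-y,0)$. As $R\to\infty$, we have $\int\chi(t/R)\log|1-z/t|\,dt\to\pi|y|$. Hence $N\int\psi\,d\omega-sg(z)\to-V_\ell(y)$ for $y\neq0$.

So the exact conditional law in $Q$ is close, in expected total variation, to the law in (D) with cutoff $R$. The error tends to zero when $N\to\infty$ and then $R\to\infty$. The cutoff law depends continuously on the configuration in a bounded set, provided that no point lies on $\partial Q$, which holds almost surely by (A). Finally, (B) shows that the harmonic functions defining $U$ converge almost surely, uniformly on $Q$, once a fixed initial term is subtracted. This proves (D). ∎

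Fix $\theta\in(0,1/4)$ with $1+3\theta<\beta/2-1$, and put $\eta=\theta/4$. Define
$$\tau_{ij}=\frac{(y_i-y_j)^2}{|z_i-z_j|^2},\qquad T_i=\sum_{j\ne i}\tau_{ij},\qquad T_i^*=\sum_{j\ne i}\tau_{ij}\langle x_i-x_j\rangle^\theta .$$

**Lemma 9.** *Every process satisfying (A)–(D) is stationary under horizontal translations. Almost surely,*
$$D(x)=O(\langle x\rangle^\eta),\qquad y_j=O(\langle x_j\rangle^{1-\theta}).$$
*The sums of $|y_j|$ and of $T_j^*$ over a vertical strip of unit width have finite means.*

*Proof.* By (B), the number of points with $|x-x_0|\le2^k$ and $\langle y\rangle\asymp2^k$ has $L^p$ norm $O(1+k)$. Interpolating with (A) and summing over $k$, we see that the counts in unit strips have uniformly bounded moments of every order.

Approximate the indicator of the strip over $(0,x]$ by a smooth function. Cut it off at height $x$, and smooth its sides over a width comparable to $\langle y\rangle$ at height $y$. The integral in (B) is then $O(\log(2+x))$. Property (B) and the preceding bounds on counts give $\|D(x)\|_p\lesssim\log^2(2+|x|)$. The Borel–Cantelli lemma gives the bound on $D$.

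The bound on $y_j$ follows from (A), because $(1-\theta)(\beta/2-1)>1$. Also,
$$\tau_{ij}\langle x_i-x_j\rangle^\theta\lesssim(\langle y_i\rangle+\langle y_j\rangle)^{1+2\theta}\langle x_i-x_j\rangle^{-1-\theta}.$$
By (A), the sum of $\langle y_j\rangle^{1+3\theta}$ over a unit strip has bounded mean. Hölder's inequality gives the last claim.

Bounded strips contain finitely many points. Exhausting such a strip by squares, (D) gives the usual change of variables formula for horizontal motions of its points. The Radon–Nikodym factor is the Jacobian times $e^{\beta\Delta}$. Here $\Delta$ is the change in $\sum_{i<j}\log|z_i-z_j|$, summed over the points with $|x_j|\le R$, as $R\to\infty$.

To prove stationarity, fix $t$. Let $v=t$ for $|x|\le M$, let $v=0$ for $|x|\ge M^2$, and interpolate linearly in $\log|x|$. Let $J_\pm$ be the Radon–Nikodym factors of the motions $x\mapsto x\pm v(x)$. The first-order terms cancel in their product, so $J_+J_-\ge e^{-CY}$, where
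$$Y=\sum_iv'(x_i)^2+\sum_{i\ne j}\Big(\frac{v(x_i)-v(x_j)}{x_i-x_j}\Big)^2 .$$
The second moment bound for strip counts gives $\mathbb EY=O(t^2/\log M)$. Since $\mathbb EJ_\pm=1$, it follows that $\mathbb E(\sqrt{J_+}-\sqrt{J_-})^2\to0$ as $M\to\infty$. Thus $X+t$ and $X-t$ have the same law. ∎

## 6. Uniqueness

Let $X^1,X^2$ be independent processes satisfying (A)–(D), possibly with different laws. Let $F(X)=\exp(-\sum_j\psi(z_j))$ with $0\le\psi\in C_c^1(\mathbb C)$. Let $\bar F_i$ be the ergodic average of $t\mapsto F(X^i-t)$. We will prove that
$$\bar F_1=\bar F_2\quad\text{almost surely.}\tag{13}$$

By independence, (13) makes both averages equal to the same constant. The two laws then have the same Laplace functional, so they coincide. The law is ergodic, because the functions $F$ span a dense subspace of $L^2$. Together with Proposition 8, this proves Theorem 1. The statement about the intensity follows from Theorem 2 for the disc and the uniform integrability given by (6).

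Suppose that (13) fails. After relabelling, $\mathbb P(\bar F_1-\bar F_2>\alpha)>0$ for some $\alpha>0$.

### 6.1 Good sites and the exchange

Let $L$ be a large integer. Dyadic sums below run over $1,2,4,\dots$. Define
$$\operatorname{Osc}(r)=\sup\Big\{\Big|\int f(x/r)\,dD(x)\Big|:\ f\in C_c^\infty(-3,3),\ \|f\|_{C^7}\le1\Big\}.$$
Expanding $f$ in a Fourier series and using (C) gives $\mathbb E\operatorname{Osc}(r)\le C$.

Call $a\in\mathbb Z$ *good* if $\bar F_1-\bar F_2>\alpha$ and if both configurations satisfy the following conditions after $a$ is translated to the origin.

**(G1)** For all $x$ and $j$: $|D(x)|\le M\langle x\rangle^\eta$, $\ |y_j|\le M\langle x_j\rangle^{1-\theta}$, and $|x_j|\ge1/M$.

**(G2)** For each of the marks $m_j=y_j,\,|y_j|,\,T_j,\,T_j^*$, the ergodic average $\bar m$ per unit length satisfies $|\bar m|\le M$, and
$$\Big|\sum_{0<\pm x_j\le r}m_j-\bar mr\Big|\le r\varepsilon(r)\qquad(r\ge1).$$
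The same estimate holds for $\int_0^rF(X\mp t)\,dt$.

**(G3)** $\displaystyle\sum_{\text{dyadic }R\le L}\varepsilon(R)\sum_{\text{dyadic }r}\min(r/R,R/r)^{1/2}\operatorname{Osc}(r)\le\varepsilon_L\log L$.

By Lemma 9 and the theorems of Birkhoff and Egorov, we can fix $M$ and a bounded function $\varepsilon(r)\downarrow0$ so that all conditions except (G3) hold with positive probability. The left side of (G3) has mean $o(\log L)$. By Markov's inequality, we can therefore choose $\varepsilon_L\to0$ so that each site is good with probability at least some $p_0>0$, for all large $L$. Constants below may depend on these choices, but not on $L$.

Let $a<b$ be integers. Consider pairs of configurations with equally many points in the strip over $I=(a,b)$. Translate so that $a=0$, and put
$$w=D_2-D_1,\qquad\varrho(x)=1+\operatorname{dist}(x,\{0,b\}).$$
Since $w(0)=w(b)=0$, the restriction of $w$ to $I^c$ depends only on the points outside the strip. Suppose that $|w|\le2M\varrho^\eta$ on $I^c$. For $x\in I$ define
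$$v_0(x)=\int_{I^c}P(x,t)w(t)\,dt,\qquad P(x,t)=\frac1{\pi|t-x|}\sqrt{\frac{x(b-x)}{t(t-b)}} .$$
Here $P$ is the harmonic measure of the slit plane $\mathbb C\setminus I^c$. So $v_0$ is the restriction to $I$ of the harmonic extension of $w$ from the slits. That extension is even in $y$, so its vertical derivative vanishes on $I$. If we set $v_0=w$ on $I^c$, this says that
$$\text{p.v.}\int_{\mathbb R}\frac{v_0(x)-v_0(t)}{(x-t)^2}\,dt=0\qquad(x\in I).\tag{14}$$

Multiply $v_0$ on $I$ by a smooth cutoff that vanishes within $r_0$ of the endpoints and equals $1$ beyond distance $2r_0$. Call the result $v$. The formula for $P$ gives
$$|v^{(k)}|\lesssim\varrho^{\eta-k},\qquad 0\le k\le3,\tag{15}$$
uniformly in $r_0\ge1$. Fix $r_0$ so large that $|v'|\le1/2$. Then $\varphi(x)=x+v(x)$ is a diffeomorphism of $I$. Let it act on the strip without changing heights. If the assumed bound on $w$ fails, put $\varphi=\mathrm{id}$.

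The *exchange* keeps both exteriors and replaces the interiors by
$$(X^1_I,X^2_I)\longmapsto(\varphi X^2_I,\ \varphi^{-1}X^1_I).$$
It is an involution, because $\varphi$ depends only on the exteriors. It preserves the number of points in each copy, and it only exchanges their heights. So the normalizing constants and the terms $V_\ell$ in (D) cancel.

Its Radon–Nikodym factor is therefore $Je^{\beta\Delta}$. Here $J$ is the Jacobian, and $\Delta$ is the change in $\sum_{i<j}\log|z_i-z_j|$, added over the two copies.

**Proposition 10.** *If $a$ and $b$ are good, $\sqrt L\le b-a\le L$, and the counts in the strip agree, then*
$$\log J+\beta\Delta\ge-o(\log L),$$
*uniformly in the configurations.*

### 6.2 Proof of Proposition 10

Write
$$\log|z_i-z_j|=\log|x_i-x_j|+W(x_i-x_j,y_i-y_j),\qquad W(x,y)=\tfrac12\log(1+y^2/x^2).$$
Accordingly, $\Delta=\Delta_{\rm line}+\Delta_{\rm in}+\Delta_{\rm cross}$. The last two terms are the changes in $\sum W$ over pairs with two points, respectively one point, in the strip. We write $\varrho_i=\varrho(x_i)$.

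**Step 1: $\log J+\beta\Delta_{\rm line}=O(1)$.**

Let $A$ and $B$ be the counting measures of the real parts of $X^2_I$ and $\varphi^{-1}X^1_I$. By (G1) and (15), their counting functions, started at either endpoint, differ from the length $u$ by $O(\langle u\rangle^\eta)$. Since their masses agree, $e(x)=(A-B)((0,x])$ is $O(\varrho^\eta)$.

Let $U_i(x)$ be the symmetric sum of $\log|1-x/x_j|$ over the exterior points of $X^i$. Put
$$k(x,t)=\log\frac{\varphi(x)-\varphi(t)}{x-t},\qquad\Psi(x)=\frac12\int k(x,t)\,d(A+B)(t)+U_1(\varphi(x))-U_2(x).$$
Expanding the pair sums gives the exact identity
$$\log J+\beta\Delta_{\rm line}=\int_I\Big[\beta\Psi+\Big(1-\frac\beta2\Big)\log\varphi'\Big]\,d(A-B).\tag{16}$$
We claim that $\Psi'=O(\varrho^{2\eta-2})$. Since $(\log\varphi')'=O(\varrho^{\eta-2})$, integration by parts then bounds (16) by $C\int_I\varrho^{3\eta-2}=O(1)$.

From (15), treating the cases $|x-t|\le\varrho(x)/2$ and $|x-t|>\varrho(x)/2$ separately, we get
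$$|\partial_xk|\lesssim\frac{\varrho(x)^{\eta-1}}{\varrho(x)+|x-t|},\qquad|\partial_x\partial_tk|\lesssim\frac{\varrho(x)^{\eta-1}+\varrho(t)^{\eta-1}}{(\varrho(x)+|x-t|)^2}.$$
Integrate by parts, starting the counting functions at the endpoint nearest to $x$. This shows that replacing $\frac12d(A+B)$ by $dt$ in $\Psi'(x)$ costs $O(\varrho(x)^{2\eta-2})$. The first bound also gives $\int_I|\partial_xk\cdot v'(t)|\,dt=O(\varrho(x)^{2\eta-2})$.

Put $\mu(x)=\text{p.v.}\int_I\frac{dt}{x-t}$. Writing $dt=\varphi'(t)\,dt-v'(t)\,dt$, we obtain
$$\int_I\partial_xk\,dt=\varphi'(x)\mu(\varphi(x))-\mu(x)-\text{p.v.}\int_I\frac{v'(t)\,dt}{x-t}+O(\varrho^{2\eta-2}).$$
Also $U_i'=-\mu+R_i$, where $R_i(x)=\int_{I^c}dD_i(t)/(x-t)$. At distance at least $1$ from the endpoints, (G1) gives $R_i=O(\varrho^{\eta-1})$ and $R_i'=O(\varrho^{\eta-2})$. Since $\varphi$ is the identity near the endpoints, throughout $I$ we have
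$$\varphi'\cdot(R_1\circ\varphi)=R_1+O(\varrho^{2\eta-2}).$$

The terms containing $\mu$ cancel in $\Psi'$. Extending $v$ by $w$ on $I^c$, we are left with
$$\Psi'(x)=-\text{p.v.}\int_{\mathbb R}\frac{dv(t)}{x-t}+O(\varrho^{2\eta-2})=-\text{p.v.}\int_{\mathbb R}\frac{v(x)-v(t)}{(x-t)^2}\,dt+O(\varrho^{2\eta-2}).$$
The function $v-v_0$ is bounded and is supported within $2r_0$ of the endpoints. So, by (14), the last integral is $O(\varrho^{-2})$ when $\varrho\ge4r_0$. It is bounded when $\varrho\le4r_0$, because $w$ vanishes within $1/M$ of the endpoints. This proves the claim.

**Step 2: $\Delta_{\rm in}=o(\log L)$.**

The map $\varphi$ multiplies $x_i-x_j$ by $1+Q_{ij}$, where $Q_{ij}=(v(x_i)-v(x_j))/(x_i-x_j)$. This changes $W$ by $-\tau_{ij}(Q_{ij}+O(Q_{ij}^2))$. By (15),
$$|Q_{ij}-v'(x_i)|+Q_{ij}^2\lesssim\varrho_i^{\eta-1-\theta}\langle x_i-x_j\rangle^\theta .$$
If $x_j\notin I$, then $|v'(x_i)|$ satisfies the same bound. Hence the contribution of $X^2_I$ to $\Delta_{\rm in}$ is
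$$-\frac12\sum_{x_i\in I}v'(x_i)T_i+O\Big(\sum_{x_i\in I}\varrho_i^{\eta-1-\theta}T_i^*\Big).$$
The error is $O(1)$ by (G2), since $\eta<\theta$. The contribution of $X^1_I$ has the same form with the opposite sign, because $(\varphi^{-1})'=1-v'+O(\varrho^{2\eta-2})$.

Now $\int_Iv'=0$. Integrate by parts on each half of $I$ and use (G2). This gives
$$\Big|\sum_{x_i\in I}v'(x_i)T_i\Big|\lesssim\sum_{\text{dyadic }R\le L}\varepsilon(R)\sup_{R\le\operatorname{dist}(x,I^c)\le2R}\big(R|v'(x)|+R^2|v''(x)|\big).\tag{17}$$

We bound the supremum. By symmetry take $2r_0<x\le b/2$, and let $n\in\{1,2\}$. Put
$$f(t)=\int_{(-\infty,t)\setminus I}x^n\partial_x^nP(x,t')\,dt' .$$
Since $P(x,\cdot)$ has mass one, $f$ vanishes at $\pm\infty$, and $x^nv^{(n)}(x)=-\int f\,dw$. On $I$, the function $f$ equals a constant of size $O(\sqrt{x/b})$.

Subtract from $f$ this constant times a cutoff that equals $1$ on $[-b,2b]$ and is supported in $(-3b,3b)$. The remainder $\tilde f$ vanishes on $I$. With $u=\operatorname{dist}(t,I)$, the formula for $P$ gives
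$$|\tilde f^{(m)}(t)|\lesssim u^{-m}\min(u/x,x/u)^{1/2},\qquad0\le m\le7 .$$
Decompose $\tilde f$ dyadically in $u$. The part with $u\le1$ contributes $O(1)$ by (G1). Thus
$$|x^nv^{(n)}(x)|\lesssim1+\sum_{\text{dyadic }r}\min(r/x,x/r)^{1/2}\operatorname{Osc}^*(r),$$
where $\operatorname{Osc}^*$ is the sum of $\operatorname{Osc}$ over both copies and both endpoints. By (G3), the right side of (17) is $o(\log L)$.

**Step 3: $\Delta_{\rm cross}=2(\bar y_1-\bar y_2)^2\log b+o(\log L)$.** Here $\bar y_1,\bar y_2$ are the ergodic averages of the heights in the two copies.

Let $i$ be an interior point, in its old or new position, and let $j$ be an exterior point of either copy. By (G1), their horizontal distance $u$ satisfies $u\gtrsim\varrho_i+\varrho_j$, and $|y_i|+|y_j|\lesssim u^{1-\theta}$. Since $\partial_y^2W(u,y)=u^{-2}+O(y^2u^{-4})$,
$$W(u,y_i-y_j)=W(u,y_i)+W(u,y_j)-\frac{y_iy_j}{u^2}+O\Big(\frac{|y_iy_j|}{u^{2+2\theta}}\Big).\tag{18}$$
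By (G2), the errors sum to $O(1)$.

For the first two terms, use (G1), (15) and the bounds $W\le y^2/u^2$ and $|\partial_uW|\le y^2/u^3$. With $x_i$ denoting the old position, they give
$$\sum_jW(u,y_i)=\int_{I^c}W(x_i-t,y_i)\,dt+O(y_i^2\varrho_i^{\eta-2}),$$
$$\sum_iW(u,y_j)=\int_IW(x_j-t,y_j)\,dt+O(y_j^2\varrho_j^{\eta-2}).$$
These errors also sum to $O(1)$, because $y^2\varrho^{\eta-2}\lesssim|y|\varrho^{\eta-1-\theta}$. Each point of either copy contributes the same integral before and after the exchange, so the integrals cancel.

In the third term of (18) we may use the old positions, at a total cost of $O(\sum|y_iy_j|u^{\eta-3})=O(1)$. Suppose that the interior comes from copy $m$ and the exterior from copy $n$. Treat each half-line of $I^c$ separately, and integrate by parts in both variables from its endpoint. By (G2),
$$\sum_{i,j}\frac{y_iy_j}{(x_i-x_j)^2}=2\bar y_m\bar y_n\log b+O\Big(1+\sum_{\text{dyadic }R\le L}\varepsilon(R)\Big).$$
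The exchange replaces the pairs $(m,n)=(1,1),(2,2)$ by $(1,2),(2,1)$. The minus sign in (18) gives the stated formula.

The leading term in Step 3 is nonnegative. Steps 1–3 therefore prove Proposition 10. ∎

### 6.3 Counting the cuts

Put $\Phi(t)=F(X^1-t)-F(X^2-t)$. For a constant $r_1$, call $a\in\mathbb Z$ a *wall* if
$$\int_{a-r}^a\Phi>0>\int_a^{a+r}\Phi\qquad\text{for all }r_1\le r\le\sqrt L/2 .$$
Two walls cannot be at a distance between $r_1$ and $\sqrt L/2$, since the integral between them would have both signs. By stationarity,
$$\mathbb P(a\text{ is a wall})\lesssim L^{-1/2}.\tag{19}$$

Under the hypotheses of Proposition 10, the site $a$ is a wall after the exchange, provided that $r_1$ is large enough. To see this, take $a=0$. On the left, (G2) shows that the averages of $\Phi$ are close to $\bar F_1-\bar F_2>\alpha$. On the right, for $0<t\le3b/4$, (G1) and (15) give
$$|F(\varphi X_I^2-\varphi(t))-F(X^2-t)|\lesssim\langle t\rangle^{2\eta-1},\qquad|\varphi'(t)-1|\lesssim\langle t\rangle^{\eta-1}.$$
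The same bounds hold for $\varphi^{-1}$ and $X^1$. So the averages on the right are close to $\bar F_2-\bar F_1<-\alpha$. The choice of $r_1$ does not depend on $L$.

Finally, consider the good sites in $[0,L)$. Their expected number is at least $p_0L$. By (G1), the integer-valued function $D_2-D_1$ takes $O(L^\eta)$ values on them. By the Cauchy–Schwarz inequality, the expected number of pairs of good sites with equal values is $\gtrsim L^{2-\eta}$. Equal values mean equal counts in the strip between the two sites.

Only $O(L^{3/2})$ pairs are closer than $\sqrt L$, and $\eta<1/2$. Hence there is a deterministic pair $a<b$ for which the hypotheses of Proposition 10 hold on an event $E$ with $\mathbb P(E)\gtrsim L^{-\eta}$. Changing variables by the exchange gives
$$\mathbb P(a\text{ is a wall})\ge\mathbb E\big[\mathbf 1_E\,Je^{\beta\Delta}\big]\ge L^{-\eta-o(1)}.$$
This contradicts (19) for large $L$. So (13) holds, and Theorem 1 is proved. ∎

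## References

[A] T. Assiotis, *Uniqueness for DLR equations of Sine$_\beta$*, arXiv:2609.06832.

[AR] Y. Ameur, J. L. Romero, *The planar low temperature Coulomb gas: separation and equidistribution*, arXiv:2010.10179.

[BL] J. Boursier, T. Leblé, *Existence of a fluid phase for the two-dimensional one-component plasma*, arXiv:2611.17174.

[CL] S. Chabredier, T. Leblé, *DLR variational principle for the one-dimensional log-gas and another proof of existence of Sine$_\beta$*, arXiv:2611.19271.

[CW] J. Cronvall, A. Wennman, *A direct approach to soft and hard edge universality for random normal matrices*, arXiv:2511.18628.

[DHLM] D. Dereudre, A. Hardy, T. Leblé, M. Maïda, *DLR equations and rigidity for the Sine-beta process*, Comm. Pure Appl. Math. 74 (2021).

[EHL] M. Erbar, M. Huesmann, T. Leblé, *The one-dimensional log-gas free energy has a unique minimizer*, Comm. Pure Appl. Math. 74 (2021).

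[FP] J. Fröhlich, C. Pfister, *On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems*, Comm. Math. Phys. 81 (1981).

[HW] H. Hedenmalm, A. Wennman, *Planar orthogonal polynomials and boundary universality in the random normal matrix model*, Acta Math. 227 (2021).

[J] K. Johansson, *On fluctuations of eigenvalues of random Hermitian matrices*, Duke Math. J. 91 (1998).

[JV] K. Johansson, F. Viklund, *Coulomb gas and the Grunsky operator on a Jordan domain with corners*, arXiv:2309.00308.

[L] D. S. Lubinsky, *Universality type limits for Bergman orthogonal polynomials*, Comput. Methods Funct. Theory 10 (2010).

[LS] T. Leblé, S. Serfaty, *Fluctuations of two dimensional Coulomb gases*, Geom. Funct. Anal. 28 (2018).

[Sh] S. Sheffield, *Random surfaces*, Astérisque 304 (2005).

[SS] B. Simon, A. Sokal, *Rigorous entropy-energy arguments*, J. Stat. Phys. 25 (1981).

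[ST] L. Šamaj, E. Trizac, *Counter-ions at charged walls: two-dimensional systems*, arXiv:1012.4983.

[SY] C. D. Sinclair, M. L. Yattselev, *Universality for ensembles of matrices with potential theoretic weights on domains with smooth boundary*, arXiv:1108.3052.

[T] E. Thoma, *Overcrowding and separation estimates for the Coulomb gas*, arXiv:2210.05902; *A maximum principle for the Coulomb gas*, arXiv:2501.02733.
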